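# Complete intersection models in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every integral scheme of finite type over a field or a Dedekind domain admits a projective birational morphism from a local complete intersection. In particular, Gorenstein birational models exist in all dimensions and characteristics. We deduce Haution's integrality conjecture for the Chern character, and that every valuation ring is a filtered union of complete intersections. The proof uses one finite set of polynomials that contains a system of key polynomials for every valuation.

## 1. Introduction

### Previous results

Resolution of singularities is known in characteristic zero [Hi] and in dimension at most three [CP]. There are preprints addressing the general case, such as [Hu, Ti], but I know of no accepted proof. Regular models exist after a finite extension of the function field [dJ, Tem].

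If the function field must be preserved, one can ask how mild the singularities can be made. Faltings [Fa] asked for Cohen–Macaulay models, and Kawasaki [Ka] constructed them. Česnavičius [Če] did so without changing the Cohen–Macaulay locus, and MacBrough [MB] recently obtained normal Cohen–Macaulay models. Tavanfar [Ta] obtained quasi-Gorenstein finite covers, which change the function field. In the hierarchy

$$\text{regular}\ \Rightarrow\ \text{complete intersection}\ \Rightarrow\ \text{Gorenstein}\ \Rightarrow\ \text{Cohen–Macaulay},$$

the existence of birational models in the two middle classes has, to my knowledge, remained open in positive and mixed characteristic. We settle both cases.

### New results

A finite type morphism of Noetherian schemes is **lci** if it is locally a regular immersion followed by a smooth morphism.

A **boundary** on an integral Noetherian scheme $B$ is a finite family $D=(D_i)$ of effective Cartier divisors such that, at each point $b$, the local equations of the $D_i$ through $b$ form a regular sequence. We say that $(B,D)$ is **snc at $b$** if the quotient of $\mathcal O_{B,b}$ by this sequence is regular. Equivalently, $\mathcal O_{B,b}$ is regular and the sequence is part of a regular system of parameters.

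**Theorem A.** *Let $R$ be a field or a Dedekind domain, $X$ an integral $R$-scheme of finite type, and $\mathcal I\subset\mathcal O_X$ a nonzero coherent ideal. There are an integral scheme $\widetilde X$, a projective birational morphism $\widetilde X\to X$, and a boundary $D$ on $\widetilde X$ such that:*

1. *$\widetilde X\to\operatorname{Spec}R$ is lci. In particular, every local ring of $\widetilde X$ is a regular local ring modulo a regular sequence, and $\widetilde X$ is Gorenstein.*
2. *$\mathcal I\mathcal O_{\widetilde X}$ is locally generated by one monomial in the equations of the $D_i$.*
3. *$(\widetilde X,D)$ is snc at every point of residue characteristic zero.*

No perfectness, separability or excellence is assumed. The proof uses no earlier resolution, alteration or Macaulayfication theorem, apart from subdivision of fans. Over a field of characteristic zero, part 3 recovers the weak Hironaka theorem of [AdJ, BP].

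For the first application, let $\operatorname{ch}_i\colon K_0'(X)\to \mathrm{CH}_i(X)_{\mathbb Q}$ be the components of the Riemann–Roch transformation [Fu, Theorem 18.3]. Put $\tau_n=\prod_p p^{\lfloor n/(p-1)\rfloor}$.

**Corollary B (Haution's conjecture).** *Let $X$ be quasi-projective over any field, and let $\mathcal F$ be a coherent sheaf with support of dimension at most $d$. For every $n\ge0$, the class $\tau_n\operatorname{ch}_{d-n}[\mathcal F]$ lies in the image of $\mathrm{CH}_{d-n}(X)$.*

Haution [Ha] conjectured this one prime $p$ at a time. He proved it when $p$ is different from the characteristic, and for $n<p(p-1)$ in characteristic $p$.

**Corollary C.** *Let $V$ be a valuation ring that is an algebra over a field or Dedekind domain $R$, for example $R=\mathbb Z$. Then $V$ is a filtered union of subalgebras of the form $R[T_1,\dots,T_N]/(\text{regular sequence})$.*

In mixed characteristic, Popescu proved that $V$ is a filtered colimit of complete intersections over $\mathbb Z_{(p)}$ if $V$ is henselian and its value group modulo $\mathbb Z v(p)$ has no $p$-torsion. See [Po], which also treats more general bases under similar hypotheses. Corollary C removes both hypotheses.

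Theorem A does not assert that $\widetilde X$ is normal, or that $\widetilde X\to X$ is an isomorphism over the regular locus. It therefore does not contain those refinements in [MB] and [Če].

### Method and credit

The starting point is the idea of Novacoski and Spivakovsky [NS2, §3 and §5.1]. In a simple extension of valued fields, a complete set of key polynomials, suitably rescaled, gives generators of the valuation ring, and expansions in the key polynomials give simple relations. They use this to compute Kähler differentials.

Key polynomials depend on the valuation, and a complete set may be infinite. We get around both problems by closing a finite set $S$ of polynomials under Euclidean division. For *every* valuation, $S$ then contains polynomials that behave like key polynomials for the members of $S$. The resulting relations have triangular initial forms, which form a regular sequence. Since the generators no longer depend on the valuation, a single toric compactification works everywhere and no patching is needed.

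Resolving by re-embedding and toric modification is Teissier's programme [Tei]. The toric step follows ideas of Khovanskii [Kh] and Tevelev [Tev]. Closure under remainders and derivatives is borrowed from the Cohen–Hörmander method of quantifier elimination [Hö]. Lemma 2.3 is a variant of known facts about truncated valuations [NS1, No], and we prove it in full.

We use the following standard facts.

- Regular sequences in a Noetherian local ring can be permuted [Ma, §16].
- A local subring of a field is dominated by a valuation ring of that field [Ma, Theorem 10.2].
- Regularity descends along flat local maps of Noetherian local rings [Ma, Theorem 23.7].
- A projective fan has a smooth projective refinement [CLS, Theorem 11.1.9].
- Among Noetherian schemes, lci morphisms and projective morphisms are stable under composition.

## 2. Key polynomials inside a finite set

In §§2–3, $L=K(\xi)\ne K$ is a simple field extension. If $\xi$ is algebraic, let $g$ be its monic minimal polynomial and $n=\deg g$. If $\xi$ is transcendental, put $n=\infty$ and ignore every mention of $g$.

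Let $\mathcal P$ be the set of nonzero polynomials in $K[x]$ of degree less than $n$. Thus $f(\xi)\neq0$ for $f\in\mathcal P$. For nonconstant $q$, every $f\in K[x]$ has a unique **$q$-expansion**

$$f=\sum_j a_jq^j,\qquad \deg a_j<\deg q.$$

For $S\subset\mathcal P$, let $S^+$ be the set of its nonconstant members.

**Definition 2.1.** A finite set $S\subset\mathcal P$ is **closed** if $x\in S$ and, for each $f\in S\cup\{g\}$, it contains

- all nonzero coefficients of the $q$-expansion of $f$, for every $q\in S^+$;
- the derivative $f'$, if $f'\ne0$.

Derivatives are needed only for part 3 of Theorem A.

**Lemma 2.2.** *Every finite subset of $\mathcal P$ lies in a closed set.*

*Proof.* Adjoin $x$, and adjoin $g'$ if it is nonzero. Let $N$ be the largest degree in the resulting set $S$.

For $d=N,N-1,\dots,1$ in turn, do the following. For each $q\in S$ of degree $d$, adjoin $q'$ and the coefficients of the $q$-expansions of all $f\in S\cup\{g\}$ with $\deg f\ge d$, omitting zeros.

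Stage $d$ adds finitely many polynomials, all of degree less than $d$. Hence the members of degree at least $d$ are final when stage $d$ begins. If $\deg f<\deg q$, the only coefficient of the $q$-expansion is $f$ itself. So the final set is closed. ∎

Let $v$ be any valuation on $L$, of any rank and possibly trivial. Extend it to an algebraic closure $\bar L$, with residue field $\kappa$. As in [NS2], put

$$\nu(f)=v(f(\xi)),\qquad \delta(f)=\max\{v(\xi-\theta):\theta\in\bar L,\ f(\theta)=0\}.$$

Set $\delta=-\infty$ on nonzero constants. Then $\delta$ is finite on nonconstant members of $\mathcal P$, and $\nu(g)=\delta(g)=\infty$.

**Lemma 2.3.** *Let $q\in\mathcal P$ be nonconstant, and let $f=\sum a_jq^j$ be the $q$-expansion of some $f\in\mathcal P\cup\{g\}$. Suppose that $\delta(a_j)<\delta(q)$ whenever $a_j\ne0$. Put*

$$\mu=\min_j\nu(a_jq^j),\qquad J=\{j:\nu(a_jq^j)=\mu\}.$$

*(a) If $\delta(f)\le\delta(q)$, then $\nu(f)=\mu$.*

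*(b) If $\delta(f)>\delta(q)$, then $\nu(f)>\mu$, and hence $|J|\ge2$.*

*(c) If $\operatorname{char}\kappa=0$ and $\delta(f')\le\delta(q)<\delta(f)$, then $\nu\big(\sum_{j\in J}j\,a_jq^j\big)=\mu$.*

*Proof.* Choose $e\in\bar L^\times$ with $v(e)=\delta(q)$, and write $h^*(T)=h(\xi+eT)$. Let $w$ be the Gauss valuation on $\bar L[T]$, given by the least value of a coefficient. The *reduction* of a nonzero polynomial is obtained by scaling it to have $w=0$ and passing to $\kappa[T]$. It is defined up to $\kappa^\times$.

For $h\in\mathcal P$ we have

$$h^*(T)=h(\xi)\prod_{\theta}\Big(1+\frac{e}{\xi-\theta}T\Big),$$

where $\theta$ runs over the roots of $h$ with multiplicity. This gives three cases.

1. If $\delta(h)<\delta(q)$, then $h^*/h(\xi)$ has integral coefficients and reduces to $1$.
2. If $\delta(h)=\delta(q)$, then $h^*/h(\xi)$ has integral coefficients and reduces to a nonconstant polynomial with constant term $1$.
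3. If $\delta(h)>\delta(q)$, then $w(h^*)<\nu(h)$. This also holds for $h=g$.

Let $H\in\kappa[T]$ be the image of $q^*/q(\xi)$. It is nonconstant and $H(0)=1$. Choose $\lambda\in L$ of value $\mu$, and put $c_j=a_j(\xi)q(\xi)^j/\lambda$. Then

$$\frac{f^*}{\lambda}=\sum_{a_j\neq0}c_j\,\frac{a_j^*}{a_j(\xi)}\Big(\frac{q^*}{q(\xi)}\Big)^j$$

has integral coefficients. It reduces to $\Phi(H)$, where $\Phi(U)=\sum_{j\in J}\bar c_jU^j\ne0$. Since $H$ is nonconstant, $\Phi(H)\ne0$. Hence $w(f^*)=\mu$, and (a) and (b) follow from cases 1–3 applied to $f$.

In (c), $\Phi$ is nonconstant by (b). In characteristic zero, the derivative $\Phi'(H)H'$ is therefore nonzero. It is thus the reduction of $(f^*)'=e\,(f')^*$. By cases 1 and 2 applied to $f'$, its constant term $\Phi'(1)H'(0)$ is nonzero. So $\sum_{j\in J}j\bar c_j=\Phi'(1)\ne0$, which is (c). ∎

## 3. A triangular presentation for every valuation

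Fix a closed set $S$, and let $C=S\cap K$. Suppose given a subring $A\subset K$, nonzero elements $\pi_1,\dots,\pi_r\in A$, and expressions

$$c=u_c\,\pi^{\alpha_c}\qquad(c\in C,\ u_c\in A^\times,\ \alpha_c\in\mathbb Z^r).\tag{3.1}$$

Put $M=\mathbb Z^r\oplus\mathbb Z^{S^+}$, so that

$$A[M]=A[z_1^{\pm1},\dots,z_r^{\pm1},\ y_f^{\pm1}\ (f\in S^+)].$$

Write $\chi^m$ for the monomial with exponent $m\in M$. Define an $A$-algebra map

$$\varepsilon\colon A[M]\to L,\qquad z_i\mapsto\pi_i,\quad y_f\mapsto f(\xi).$$

For $c\in C$ put $y_c=u_cz^{\alpha_c}$, so that $\varepsilon(y_c)=c$. Also put $y_0=y_g=0$.

Let $q\in S^+$ and $f\in S^+\cup\{g\}$, with $f\neq q$ and $\deg f\ge\deg q$. The $q$-expansion $f=\sum a_jq^j$ gives a relation

$$E(f,q)=y_f-\sum_j y_{a_j}y_q^{\,j}\ \in\ \ker\varepsilon.\tag{3.2}$$

Its nonzero terms are units of $A$ times distinct monomials. There are finitely many such relations, and they do not depend on a valuation.

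Given a valuation $v$ on $L$, the *value* of an element of $A[M]$ is the value of its image under $\varepsilon$. The **initial form** $\operatorname{in}(E)$ of a relation (3.2) is the sum of its terms of least value.

**Proposition 3.1.** *For every valuation $v$ on $L$ there are a total order on $S^+$, a subset $S^\circ\subset S^+$, and relations $E_h$ $(h\in S^\circ)$ of the form (3.2), with the following properties.*

*(a) The $z_i-\pi_i$ and the $E_h$ generate $\ker\varepsilon$.*

*(b) $\operatorname{in}(E_h)$ involves no variable $y_f$ with $f>h$. It is a polynomial of positive degree in $y_h$ whose leading coefficient is a unit of $A$ times a monomial.*

*(c) If $v$ has residue characteristic zero, then $y_h\,\partial\operatorname{in}(E_h)/\partial y_h$ has the same value as each term of $\operatorname{in}(E_h)$.*

*Proof.* **Choice of key polynomials.** Put $d_0=n$, and $q_0=g$ in the algebraic case. As long as $d_{i-1}>1$, consider

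$$S_i=\{f\in S^+:\deg f<d_{i-1}\},$$

which contains $x$. Among the members of $S_i$ with largest $\delta$, choose $q_i$ of least degree, and put $d_i=\deg q_i$. The process ends with $d_0>d_1>\dots>d_k=1$. By construction, for $1\le i\le k$ and $f\in S$,

$$\deg f<d_{i-1}\ \Rightarrow\ \delta(f)\le\delta(q_i),\qquad\quad \deg f<d_i\ \Rightarrow\ \delta(f)<\delta(q_i).\tag{3.3}$$

In particular, $\delta(q_{i-1})>\delta(q_i)$ whenever $q_{i-1}$ is defined. Since $S$ is closed, the second implication shows that Lemma 2.3 applies to the $q_i$-expansion of every member of $S\cup\{g\}$.

**Choice of relations.** Order $S^+$ by increasing degree. Put $q_i$ first among the polynomials of degree $d_i$, and break other ties arbitrarily. Let $S^\circ=S^+$ in the algebraic case and $S^\circ=S^+\setminus\{q_1\}$ in the transcendental case. For $h\in S^\circ$ define

$$E_h=\begin{cases}E(h,q_i)&\text{if }h\notin\{q_1,\dots,q_k\}\text{ and }d_i\le\deg h<d_{i-1},\\[2pt] E(q_{i-1},q_i)&\text{if }h=q_i.\end{cases}$$

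**Proof of (b) and (c).** In the first case, (3.3) and Lemma 2.3(a) give

$$\operatorname{in}(E_h)=y_h-\sum_{j\in J}y_{a_j}y_{q_i}^{\,j}.$$

The $y$-variables in the sum all precede $y_h$, so (b) and (c) hold.

In the second case, Lemma 2.3(b) gives

$$\operatorname{in}(E_h)=-\sum_{j\in J}y_{a_j}y_h^{\,j},\qquad |J|\ge2,\quad \deg a_j<\deg h.$$

This proves (b). In residue characteristic zero, $q_{i-1}'$ is a member of $S$ of degree less than $d_{i-1}$. So $\delta(q_{i-1}')\le\delta(q_i)$ by (3.3), and Lemma 2.3(c) gives (c).

**Proof of (a).** Put $A_0=A[1/(\pi_1\cdots\pi_r)]$. The quotient of $A[M]$ by the $z_i-\pi_i$ is $A_0[y_f^{\pm1}:f\in S^+]$.

Since $x\in S$, the nonzero coefficients of every member of $S\cup\{g\}$ lie in $C\subset A_0^\times$. So there is a map

$$A_0[y_f:f\in S^+]\to A_0[x],\qquad y_f\mapsto f.$$

It restricts to an isomorphism on $A_0[y_{q_k}]$, because $q_k$ is linear with unit leading coefficient.

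For each $f\in S^+\setminus\{q_k\}$, exactly one chosen relation has the form $E(f,q)$. It expresses $y_f$ as a polynomial in earlier variables, and it maps to zero in $A_0[x]$. Hence the quotient of $A_0[y_f:f\in S^+]$ by these relations is $A_0[x]$.

In the transcendental case there is no other relation, and $A_0[x]$ embeds in $L$. In the algebraic case, the one remaining relation $E(g,q_1)$ maps to $-g$. Since $g$ is monic, $A_0[x]/(g)$ is free on $1,x,\dots,x^{n-1}$, so it embeds in $L$. In both cases, inverting the elements $f(\xi)\ne0$ preserves the embedding. ∎

## 4. The relative theorem

A nonzero rational function on $(B,D)$ is **monomial** if its Cartier divisor is an integer combination of the $D_i$.

**Theorem 4.1.** *Let $L/K$ be a finitely generated field extension and $F\subset L^\times$ a finite set. There is a finite set $C\subset K^\times$ with the following property.*

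*Let $B$ be an integral Noetherian scheme with function field $K$, and $D$ a boundary for which all elements of $C$ are monomial. Then there are an integral scheme $B'$ with function field $L$, a morphism $B'\to B$ inducing $K\subset L$, and a boundary $D'$ on $B'$, such that:*

*(i) $B'\to B$ is projective and lci.*

*(ii) Each $\varphi\in F$ is monomial on $(B',D')$, and each local ring of $B'$ contains $\varphi$ or $\varphi^{-1}$.*

*(iii) If $b'\in B'$ has residue characteristic zero and $(B,D)$ is snc at its image, then $(B',D')$ is snc at $b'$.*

*Proof.* **Step 1: reduction to a simple extension.** If $L=K$, apply Steps 2–6 below with $S=C=F\cup\{1\}$, no variables $y_f$ and no relations $E_h$. The conclusions of Proposition 3.1 are then immediate.

The statement is transitive in towers $K\subset K_1\subset L$. Indeed, apply it to $(L/K_1,F)$ to obtain $C_1\subset K_1^\times$, apply it to $(K_1/K,C_1)$, and compose the two morphisms.

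So assume that $L=K(\xi)\ne K$. Write each element of $F$ as $f_1(\xi)/f_2(\xi)$ with $f_1,f_2\in\mathcal P$. Choose a closed set $S$ containing all these polynomials, and let $C=S\cap K$.

Given $(B,D)$ with $D=(D_1,\dots,D_r)$, fix expressions $\operatorname{div}(c)=\sum_i\alpha_{c,i}D_i$ for $c\in C$. Cover $B$ by affine opens $\operatorname{Spec}A$ on which each $D_i$ has an equation $\pi_i$. On each of them we are in the situation (3.1), with the same exponents $\alpha_c$.

**Step 2: the fan.** Let $\mathcal M\subset M$ be the finite set consisting of $0$ and the exponents of the $z_i$, of the $y_f$ for $f\in S$, and of all terms of all relations (3.2).

The hyperplanes $(m-m')^\perp$, for distinct $m,m'\in\mathcal M$, cut out a complete fan. It is projective, being the normal fan of the Minkowski sum of the segments $[m,m']$. Choose a smooth projective refinement $\Delta$. Then

$$m-m'\in\sigma^\vee\quad\text{or}\quad m'-m\in\sigma^\vee\qquad(\sigma\in\Delta;\ m,m'\in\mathcal M).\tag{4.1}$$

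Let $P_\Delta$ be the associated smooth projective toric scheme over $\mathbb Z$.

**Step 3: the model.** On an overlap of two affine opens of $B$, the equations $\pi_i$ change by units $u_i$. Glue the schemes $\operatorname{Spec}A\times P_\Delta$ by the torus translations $z_i\mapsto u_iz_i$, $y_f\mapsto y_f$ $(f\in S^+)$. This gives a smooth morphism $P\to B$.

This morphism is projective. An equivariant embedding of $P_\Delta$ by characters glues to an embedding of $P$ in the projective bundle of a sum of line bundles.

The toric divisors glue to Cartier divisors $P_\rho\subset P$, indexed by the primitive ray generators $\rho$ of $\Delta$. The maps $\varepsilon$ define a single morphism $\operatorname{Spec}L\to P$. Let $B'$ be its scheme-theoretic image. Then $B'$ is integral, is projective over $B$, and has function field $L$. Its generic point lies in the torus, so each $D'_\rho=P_\rho|_{B'}$ is an effective Cartier divisor, possibly empty.

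Over each $\operatorname{Spec}A$, an element $\varphi\in F$ is a unit of $A$ times $\varepsilon(\chi^{m-m'})$, with $m,m'\in\mathcal M$ independent of the chart. Hence

$$\operatorname{div}\varphi=\sum_\rho\langle m-m',\rho\rangle D'_\rho.$$

By (4.1), $\varphi$ or $\varphi^{-1}$ is regular on each toric chart. So (ii) holds once we know that $D'$ is a boundary.

It remains to show that $B'\subset P$ is a regular immersion, that $D'$ is a boundary, and that (iii) holds. All three can be checked on local rings.

**Step 4: local equations.** Fix $b'\in B'$ over $b\in B$, and replace $A$ by $\mathcal O_{B,b}$. Let $\sigma\in\Delta$ be the cone whose orbit contains $b'$, and put $M_0=\sigma^\perp\cap M$. Since $\sigma$ is smooth,

$$A[\sigma^\vee\cap M]=A[M_0][t_1,\dots,t_s],\qquad A[M]=A[M_0][t_1^{\pm1},\dots,t_s^{\pm1}].$$

Here the monomials $t_j$ are equations of the divisors $P_\rho$ through $b'$.

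Put $\mathcal O=\mathcal O_{P,b'}$ and $\mathcal O'=\mathcal O_{B',b'}$. Thus $\mathcal O'$ is the image of $\mathcal O$ in $L$. Choose a valuation $v$ of $L$ dominating $\mathcal O'$.

For $m\in\sigma^\vee\cap M$, the monomial $\chi^m$ has value zero if $m\in M_0$, and positive value otherwise. Together with (4.1), this gives, for $m,m'\in\mathcal M$,

$$\begin{aligned}v(\varepsilon\chi^m)\ge v(\varepsilon\chi^{m'})&\iff m-m'\in\sigma^\vee,\\ v(\varepsilon\chi^m)= v(\varepsilon\chi^{m'})&\iff m-m'\in M_0.\end{aligned}\tag{4.2}$$

Apply Proposition 3.1 to $v$. For $h\in S^\circ$, let $m_h$ be the exponent of a term of $\operatorname{in}(E_h)$. By (4.2),

$$G_h:=\chi^{-m_h}E_h\in A[\sigma^\vee\cap M],$$

and its image modulo $(t_1,\dots,t_s)$ is $\chi^{-m_h}\operatorname{in}(E_h)\in A[M_0]$.

Let $I=\{i:\pi_i\notin A^\times\}$. We have $v(\pi_i)>0$ for $i\in I$ and $v(\pi_i)=0$ otherwise. By (4.2), each $z_i-\pi_i$ lies in $A[\sigma^\vee\cap M]$. Its image in $A[M_0]$ is $-\pi_i$ if $i\in I$, and $z_i-\pi_i$ if $i\notin I$.

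Let $\Gamma$ be the sequence

$$(z_i-\pi_i)_{i\in I},\qquad(z_i-\pi_i)_{i\notin I},\qquad(G_h)_{h\in S^\circ},$$

with the last block in increasing order. Let $\bar\Gamma$ be its image in $A[M_0]$. The members of $\Gamma$ vanish in $\mathcal O'$, so they lie in the maximal ideal of $\mathcal O$.

**Step 5: the sequence $(t_1,\dots,t_s,\Gamma)$ is regular in $\mathcal O$.** View $\bar\Gamma$ in $A[M]\supset A[M_0]$. Up to units it is

$$(\pi_i)_{i\in I},\qquad(z_i-\pi_i)_{i\notin I},\qquad(\operatorname{in}(E_h))_{h\in S^\circ}.\tag{4.3}$$

We claim that each member of (4.3) is a nonzerodivisor modulo the preceding ones.

For the first block, this holds because $D$ is a boundary and $A[M]$ is free over $A$.

By Proposition 3.1(b), each later member is a polynomial with unit leading coefficient in a variable $T$ that occurs in no preceding member. Here $T$ is $z_i$ or $y_h$. The quotient by the preceding members therefore has the form $Q[T^{\pm1}]$ for some ring $Q$. In such a ring, a polynomial with unit leading coefficient is a nonzerodivisor. This proves the claim.

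Since $A[M]$ is faithfully flat over $A[M_0]$, the same property holds for $\bar\Gamma$ in $A[M_0]$. It then holds in the localization $\mathcal O/(t_1,\dots,t_s)$. As $t_1,\dots,t_s$ is a regular sequence in $\mathcal O$, so is $(t_1,\dots,t_s,\Gamma)$.

**Step 6: $\Gamma$ cuts out $B'$.** Permuting the sequence, we find that $\Gamma$ is regular in $\mathcal O$, and that $t_1,\dots,t_s$ is regular in any order in $\mathcal O''=\mathcal O/(\Gamma)$. In particular, $t=t_1\cdots t_s$ is a nonzerodivisor in $\mathcal O''$, so

$$\mathcal O''\subset\mathcal O''[1/t].$$

The ring $\mathcal O''[1/t]$ is a localization of $A[M]/(\Gamma)$ at elements with nonzero image in $L$. By Proposition 3.1(a), $A[M]/(\Gamma)$ embeds in $L$. Hence $\mathcal O''\to L$ is injective, that is, $\mathcal O''=\mathcal O'$.

So $B'\subset P$ is a regular immersion and $D'$ is a boundary. This proves (i) and (ii).

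**Step 7: residue characteristic zero.** Assume the hypotheses of (iii). Then $\bar A=A/(\pi_i:i\in I)$ is regular, and $v$ has residue characteristic zero.

Put $N=A[M_0]/(\bar\Gamma)$. Its local ring at $b'$ is $\mathcal O'/(t_1,\dots,t_s)$, which we must show is regular. The Laurent polynomial ring $N'=A[M]/(\bar\Gamma)$ over $N$ is the quotient of $\bar A[M]$ by the last two blocks of (4.3).

The Jacobian matrix of those equations with respect to the $z_i$ $(i\notin I)$ and the $y_h$ $(h\in S^\circ)$ is square and triangular. Up to a unit, its determinant is the product of the elements

$$\chi^{-m_h}\,y_h\,\frac{\partial\operatorname{in}(E_h)}{\partial y_h}\ \in A[M_0].$$

These have value zero by Proposition 3.1(c), so they are units at $b'$. Thus $N'$ is smooth over $\bar A$, and hence regular, at every point above $b'$. By flat descent, $N$ is regular at $b'$. ∎

**Remark 4.2.** Step 7 fails in characteristic $p$. Let $k$ be algebraically closed of characteristic $p>2$. Take $B=\operatorname{Spec}k[t]$ with boundary the two zeros of $1+t^2$, and take $g=x^p-(1+t^2)$. The set $\{x,\,1,\,-(1+t^2)\}$ is closed. The resulting curve $B'$ has the cusp $(x-1)^p=t^2$ above $t=0$.

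## 5. Proof of Theorem A

If $X\to\operatorname{Spec}R$ is not dominant, it factors through a closed point. That point is regularly immersed in $\operatorname{Spec}R$, so we may replace $R$ by its residue field. We may therefore assume that the function field $L$ of $X$ contains $K=\operatorname{Frac}R$.

Cover $X$ by finitely many nonempty affine opens

$$U_\alpha=\operatorname{Spec}R[h_{\alpha1},\dots,h_{\alpha N}],\qquad h_{\alpha i}\in L^\times.$$

On each $U_\alpha$ choose finitely many nonzero generators of $\mathcal I$. Let $\Sigma\subset L^\times$ consist of $1$, all the $h_{\alpha i}$, and all these generators. Let $F$ be the set of ratios of elements of $\Sigma$.

Theorem 4.1 gives a finite set $C\subset K^\times$. Let $B=\operatorname{Spec}R$. As boundary take the finitely many closed points at which some element of $C$ is not a unit; there are none if $R$ is a field. This pair is snc everywhere, and the elements of $C$ are monomial. We obtain $(B',D')$, with $B'$ projective and lci over $R$.

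By Theorem 4.1(ii), any two elements of $\Sigma$ are comparable under divisibility in each local ring of $B'$. Hence

$$\psi_\alpha=(1:h_{\alpha1}:\dots:h_{\alpha N})\colon B'\to\mathbb P^N_R$$

is a morphism. Put $W_\alpha=\psi_\alpha^{-1}(\mathbb A^N_R)$. Since $W_\alpha$ is integral, it maps into the closed subscheme $U_\alpha\subset\mathbb A^N_R$.

Let $\widetilde X$ be the scheme-theoretic image of $\operatorname{Spec}L\to X\times_RB'$. It is integral, and $\widetilde X\to X$ is projective and birational.

The graph of $W_\alpha\to U_\alpha$ is closed in $U_\alpha\times_RB'$, because it is the restriction of the graph of $\psi_\alpha$. It is integral with generic point $\operatorname{Spec}L$, so it equals $\widetilde X|_{U_\alpha}$. Thus $\widetilde X\to B'$ restricts to isomorphisms $\widetilde X|_{U_\alpha}\cong W_\alpha$.

Let $D$ be the pullback of $D'$. Parts 1 and 3 follow from Theorem 4.1(i) and (iii). At any point of $\widetilde X|_{U_\alpha}$, one of the chosen generators of $\mathcal I$ divides the others, and it is monomial by (ii). This gives part 2. ∎

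## 6. Applications

**Proof of Corollary B.** The deduction from birational models follows [Ha, §4]. We use the fact that $\operatorname{ch}$ commutes with projective push-forward. We also use [Ha, Proposition 4.1]: if $Z$ is a quasi-projective lci variety of dimension $d$, then $\tau_n\operatorname{ch}_{d-n}[\mathcal O_Z]$ lies in the image of $\mathrm{CH}_{d-n}(Z)$. (This holds because $\operatorname{ch}[\mathcal O_Z]$ is given by the Todd class of the virtual tangent bundle.)

Let $K'_0(X)_{(d)}$ be the subgroup generated by sheaves with support of dimension at most $d$. We prove the assertion for all its elements by induction on $d$, starting from $K'_0(X)_{(-1)}=0$.

On $K_0'(X)_{(d-1)}$ the assertion holds by induction, since $\tau_{n-1}$ divides $\tau_n$ and $\operatorname{ch}_d$ vanishes there.

Modulo this subgroup, $K'_0(X)_{(d)}$ is generated by the classes $[\mathcal O_Z]$ with $Z\subset X$ integral of dimension $d$. Let $f\colon\widetilde Z\to Z\subset X$ be given by Theorem A. Since $\widetilde Z\to Z$ is birational,

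$$[\mathcal O_Z]-f_*[\mathcal O_{\widetilde Z}]\in K_0'(X)_{(d-1)}.$$

Finally, $\tau_n\operatorname{ch}_{d-n}f_*[\mathcal O_{\widetilde Z}]=f_*\big(\tau_n\operatorname{ch}_{d-n}[\mathcal O_{\widetilde Z}]\big)$ is integral because $\widetilde Z$ is lci. ∎

Taking $n=d$ gives a concrete consequence. If $X$ is projective of dimension $d$ over any field and $\mathcal F$ is coherent, then $\tau_d\,\chi(X,\mathcal F)$ is the degree of a zero-cycle on $X$. Also, the Steenrod-type operations

$$T_i\colon \mathrm{CH}_d(X)/p\to\big(\mathrm{CH}_{d-i(p-1)}(X)/\text{torsion}\big)/p,$$

constructed in [Ha, §5] conditionally on the conjecture, now exist for all $i$ on singular varieties of characteristic $p$.

**Proof of Corollary C.** It suffices to show that each finitely generated $R$-subalgebra $A\subset V$ lies in a subalgebra of the stated form. Apply Theorem A to $X=\operatorname{Spec}A$. By the valuative criterion of properness, $\operatorname{Spec}V\to X$ lifts to $\widetilde X$, sending generic point to generic point.

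Since $\widetilde X$ is lci over $R$, the image of the closed point has an affine neighbourhood $\operatorname{Spec}A'$ with

$$A'=R[T_1,\dots,T_N][1/h]/(f_1,\dots,f_c).$$

Here the $f_i$ are polynomials forming a regular sequence in $R[T_1,\dots,T_N][1/h]$. All of $\operatorname{Spec}V$ maps into this neighbourhood, so $A\subset A'\subset V\cap\operatorname{Frac}A$. The ring $A'$ is the quotient of $R[T_0,\dots,T_N]$ by the regular sequence $hT_0-1,f_1,\dots,f_c$. ∎
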